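\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\SJ}{\mathcal J}
\newcommand{\SP}{\mathcal P}
\newcommand{\SM}{\mathcal M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\sN}{\mathsf N}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\NEXP}{\mathrm{NEXP}}

\begin{document}

\title[Recognizing $\Z^2$-tiles]{Recognizing the tiles of $\Z^2$ is NEXP-complete}
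\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite set $T\subset\Z^d$ is a $\Z^d$-tile if $\Z^d$ is the direct sum of $T$ and another set. The $\Z$-tiles are described by the Coven--Meyerowitz conditions, which can be checked in polynomial time, while the $\Z^3$-tiles cannot be recognized by any algorithm. We settle the case $d=2$. Deciding whether a finite list of points, written in binary, is a $\Z^2$-tile is NEXP-complete. It follows, with no unproved hypothesis, that the $\Z^2$-tiles have no characterization that can be verified in polynomial time. When the set is given as a bitmap, the problem is NP-hard, and it is NP-complete if the cardinality is required to have at most seven distinct prime factors.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}\label{sec:intro}

For subsets $A,B,C$ of an abelian group, the notation $C=A\oplus B$ means that $(a,b)\mapsto a+b$ is a bijection from $A\times B$ onto $C$. A finite set $T\subset\Z^d$ is a \emph{$\Z^d$-tile} if $T\oplus\SJ=\Z^d$ for some set $\SJ$, called a \emph{complement} of $T$. A set is \emph{$N$-periodic} if it is invariant under $N\Z^d$. We write $\N=\Z_{\ge0}$, $\#T$ for the cardinality of $T$, and $\omega(n)$ for the number of distinct primes dividing $n$.

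The problem of describing such decompositions goes back to de Bruijn \cite{deB50}. For the orthant $\N^d$ it has an explicit solution, due to de Bruijn \cite{deB56} for $d=1$, to Niven \cite{Niven} for $d=2$, and to Rao, Yang and Zhang \cite{RYZ} in general. The last paper points to the $\Z^d$-tiles with $d\ge2$ as the open territory beyond the orthant.

For $d=1$ there is now a characterization. Given a finite nonempty $T\subset\N$, put $T(x)=\sum_{t\in T}x^t$, and let $S_T$ be the set of prime powers $s$ for which the cyclotomic polynomial $\Phi_s$ divides $T(x)$. Coven and Meyerowitz proved the following statement except for the necessity of (T2), which is the subject of a recent preprint of Prajapati. We quote it only for comparison.

\begin{pro}[\cite{CM99,Pra}]\label{pro:CM}
The set $T$ is a $\Z$-tile if and only if

(T1) $\#T=\prod_{s\in S_T}\Phi_s(1)$, and

(T2) $\Phi_{s_1\cdots s_k}$ divides $T(x)$ whenever $s_1,\dots,s_k\in S_T$ are powers of distinct primes.
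\end{pro}

\begin{remark}
These conditions can be checked in time polynomial in the diameter \cite{KM}, and even in the binary length of the list of elements of $T$. Indeed, if $p^a\in S_T$ then $p\mid\#T$ and $p^{a-1}\le\max T$. Under (T1), condition (T2) concerns at most $\#T$ products. Finally, $\Phi_s$ divides $T(x)$ if and only if $T(x)\prod_{p\mid s}(x^{s/p}-1)\equiv0 \pmod{x^s-1}$, and for the relevant $s$ the left side has at most $(\#T)^2$ terms.
\end{remark}

For $d\ge3$ there is no effective characterization. Greenfeld and Tao \cite{GT24,GT25} found aperiodic tiles and proved undecidability when the dimension is large or unbounded. An aperiodic $\Z^3$-tile was constructed in \cite{OAI}, and Demaine and Langerman \cite{DL} showed that being a $\Z^3$-tile is undecidable.

This leaves the plane. There are criteria for polyominoes \cite{BN} and for sets of prime cardinality \cite{Szegedy,RX}. For general sets the basic result is the following theorem, which implies decidability.

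\begin{pro}[Bhattacharya \cite{Bha}]\label{pro:Bha}
Every $\Z^2$-tile has an $N$-periodic complement for some $N\ge1$.
\end{pro}

Greenfeld and Tao \cite{GT21} proved that one can take $N=O_n(D^{O(n^4)})$ for a tile with $n$ points and diameter $D$. Kolountzakis and Matolcsi \cite{KM} discussed whether recognizing tiles might be NP-complete, but we know of no published hardness result for a single tile in $\Z^2$. So it has remained possible that $\Z^2$-tiles obey a criterion like Proposition~\ref{pro:CM}. We show that they do not, by determining the exact complexity of the problem.

\subsection{The main theorem}
In the \emph{list model}, a finite set is given by the list of its points, with coordinates in binary. Recall that $\NEXP$ consists of the problems solvable in nondeterministic time $2^{s^{O(1)}}$, where $s$ is the input length. All hardness statements refer to polynomial-time many-one reductions.

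\begin{thm}\label{thm:main}
In the list model, deciding whether a finite set $T\subset\Z^2$ is a $\Z^2$-tile is $\NEXP$-complete. This remains true for sets with $\omega(\#T)\le25$.
\end{thm}

\begin{cor}\label{cor:main}
In the list model, the set of $\Z^2$-tiles belongs neither to $\NP$ nor to $\coNP$. Moreover, there is $c>0$ such that no algorithm, deterministic or nondeterministic, recognizes it in time $O(2^{s^c})$.
\end{cor}

Thus the recognition problem is in P for $d=1$, is $\NEXP$-complete for $d=2$, and is undecidable for $d\ge3$.

\subsection{Bitmaps and periods}
The difficulty does not disappear when the coordinates are small. In the \emph{bitmap model}, a subset of $\{0,\dots,D-1\}^2$ is given as an array of $D^2$ bits.

\begin{thm}\label{thm:bitmap}
In the bitmap model, recognizing $\Z^2$-tiles is $\NP$-hard. For each fixed $w\ge7$, it is $\NP$-complete on sets with $\omega(\#T)\le w$. Recognizing the tiles of the finite groups $(\Z/N\Z)^2$, given as bitmaps, is also $\NP$-complete.
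\end{thm}

The upper bounds in both theorems need a period estimate whose dependence on $\#T$ is explicit. We prove the following one.

\begin{thm}\label{thm:period}
Let $T\subset\{0,\dots,D-1\}^2$ be a $\Z^2$-tile with $n\ge2$ points. Then $T$ has an $N$-periodic complement with $N\le n^4(4D^7)^{\omega(n)}$.
\end{thm}

\begin{remark}
We have not optimized the constants $25$ and $7$. We do not know whether the bitmap problem lies in $\NP$ when $\omega(\#T)$ is unrestricted.
\end{remark}

\subsection{The method}
We follow Greenfeld and Tao \cite{GT24} in regarding a complement as the graph of a function, imposing conditions on it by several tiles, and stacking these tiles into one. The passage from a quotient of $\Z^d$ to $\Z^d$ was studied in \cite{MSS}. Tiles that exclude combinations of symbols or force nonconstancy, with a cyclic group as fibre, are the basis of \cite{OAI,DL}, and Lemmas~\ref{lem:or} and~\ref{lem:witness} provide tests of this kind.

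Those constructions compute on a free copy of $\Z^2$ and place the fibre in additional dimensions. Here everything must fit into a group of rank two, and we compute on $p$-adic digits instead. The obstacle is that a test sensitive to the $v$-th digit must leave alone all the data that depend on other digits. We overcome it by naming the $v$-th variable with a pair of depths $(v,m-v)$ at two different primes. Every other name is shallower at one of the two primes, so ``the name is not $v$'' is a disjunction of two periodicity conditions. Each variable can then be given its own group of periods. This is enough to simulate universal quantifiers and functions of prescribed subsets of them.

Section~\ref{sec:common} stacks tiles, and Section~\ref{sec:tests} builds the tests. The names are constructed in Section~\ref{sec:registers}. Section~\ref{sec:period}, which is independent of these, proves Theorem~\ref{thm:period}. Theorems~\ref{thm:main} and~\ref{thm:bitmap} are proved in Sections~\ref{sec:proof} and~\ref{sec:bitmap}.

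\section{\textbf{Common complements}}\label{sec:common}

In this section we replace several tiles with a common complement by a single tile, without leaving the plane. Let $Q=\{0,\dots,L-1\}^2$. The first lemma is classical.

\begin{lemma}\label{lem:square}
If $Q\oplus S=\Z^2$, then either the first coordinates or the second coordinates of the points of $S$ are all congruent modulo $L$.
\end{lemma}

\begin{proof}
The squares cut the row at height $y$ into intervals of length $L$, whose left ends have a common residue $\alpha(y)$ modulo $L$. If $\alpha$ is constant, the first alternative holds. If $\alpha(y)\ne\alpha(y-1)$, no square meets both rows. Then every column has an interval starting at height $y$, and the second alternative holds.
\end{proof}

Let $T_1,\dots,T_m\subset\Z^2$ have $n$ points each, and let $L>m$. Put $c_j=(j-1,j-1)$ and $Q'=Q\setminus\{c_2,\dots,c_m\}$, so that $Q'$ contains the boundary of $Q$. Define
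\begin{equation}\label{eq:stack}
T=(Q'+LT_1)\cup\bigcup_{j=2}^m(c_j+LT_j).
\end{equation}
Then $\#T=nL^2$.

\begin{pro}\label{pro:stack}
The set $T$ is a $\Z^2$-tile if and only if $T_1,\dots,T_m$ have a common complement. If $B$ is a common complement, then $LB$ is a complement of $T$.
\end{pro}

\begin{proof}
The last assertion is seen by looking at each coset of $L\Z^2$ separately.

Suppose that $T$ is a tile. By Proposition~\ref{pro:Bha} it has a periodic complement $\SJ$. The sum $S=\SJ\oplus LT_1$ is direct, and the sets $s+Q'$, $s\in S$, are disjoint. If two translates of $Q$ meet, so do their boundaries. Hence the squares $s+Q$ are disjoint. Since $S$ is periodic of density $L^{-2}$, we get $Q\oplus S=\Z^2$. Subtracting this tiling from $T\oplus\SJ=\Z^2$ gives
\[
\sum_{j=2}^m\one_{\{c_j\}}*\one_\SJ*(\one_{LT_j}-\one_{LT_1})=0 .
\]
By Lemma~\ref{lem:square}, one of the two coordinates is constant modulo $L$ on $S$, and hence on $\SJ$. The terms of the sum therefore have disjoint supports, and each vanishes. Thus $\one_\SJ*\one_Q*\one_{LT_j}=1$ for every $j$, and $\{z:Lz\in\SJ+Q\}$ is a common complement.
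\end{proof}

\begin{example}
Let $T_1=\{(0,0),(0,1)\}$ and $T_2=\{(0,0),(2^k,0)\}$. Their common complements are the sets $\{(x,y):y\equiv f(x) \bmod 2\}$ with $f(x+2^k)\equiv f(x)+1 \bmod 2$. For instance, $f$ can be the $k$-th binary digit. With $L=3$, formula \eqref{eq:stack} gives a tile with $18$ points. So a few points suffice to address a digit at any depth.
\end{example}

\section{\textbf{Labelings and tests}}\label{sec:tests}

Let $\SP$ be a finite set of primes containing $2$, let $n$ be their product, and let $K\ge1$. Put $N=n^K$ and
\[
G=(\Z/N\Z)^2=\bigoplus_{q\in\SP}G_q,\qquad G_q=(\Z/q^K\Z)^2 .
\]
The $G_q$-component of $z\in G$ is denoted by $(x_q,y_q)$. For $x\in\Z/q^K\Z$, let $[x]_0,\dots,[x]_{K-1}$ be its digits in base $q$, and let $\bar x=[x]_{K-1}$. The elements
\[
\ba_q=(q^{K-1},0),\qquad \bb_q=(0,q^{K-1})
\]
of $G_q$ have order $q$. Let $V$ be the subgroup generated by all the $\bb_q$.

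A \emph{labeling} is a map $f=(f_q):G\to\prod_{q\in\SP}\F_q$ such that
\begin{equation}\label{eq:label}
f_q(z+\bb_q)=f_q(z)+1,\qquad f_q(z+\bb_{q'})=f_q(z)\quad(q'\ne q).
\end{equation}
The map $f\mapsto f^{-1}(0)$ is a bijection from the labelings to the complements of $V$ in $G$. We write
\[
\partial_hf_q(z)=f_q(z+h)-f_q(z),\qquad s_q(z)=\partial_{\ba_q}f_q(z).
\]

A \emph{test} is a family $E$ of $n$ elements of $G$, with repetitions allowed. A labeling \emph{passes} $E$ if, for every $z\in G$, the map $e\mapsto f(z+e)$ is a bijection from $E$ to $\prod\F_q$. By \eqref{eq:label}, this happens if and only if for every $z$ exactly one member $e$ has $f(z+e)=0$.

\begin{pro}\label{pro:tests}
Given $t\ge1$ tests, one can compute in time polynomial in $n,K,t$ a set $T\subset\Z^2$ which is a tile if and only if some labeling passes all the tests. It has diameter $O(tnN)$ and cardinality $nL^2$, where $L=O(t)$ is a power of $2$. If $T$ is a tile, it has an $LN$-periodic complement.
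\end{pro}

\begin{proof}
Let $T_1\subset[0,N)^2$ be the lift of $V$. Obtain $T_2$ and $T_3$ from $T_1$ by replacing the origin with $(N,0)$ and $(0,N)$ respectively. By subtracting the tiling equations, we see that a common complement of these three sets is $N$-periodic. So their common complements are exactly the preimages in $\Z^2$ of the sets $f^{-1}(0)$.

For each test $E$, lift the family $-E$ to $n$ distinct points of $[0,nN)^2$. The preimage of $f^{-1}(0)$ is a complement of this set if and only if $f$ passes $E$. Now apply Proposition~\ref{pro:stack} to these $t+3$ sets.
\end{proof}

\subsection{Disjunctions}
A \emph{switch} at $q$ consists of a map $\tau:\F_q\to G$ and a nonempty set $Z\subset\F_q$. Given $f$ and $z$, it defines a map of $\F_q$ to itself,
\[
\phi_z(k)=k+\partial_{\tau(k)}f_q(z).
\]
The switch is \emph{closed} at $z$ if $\phi_z(Z)\subset Z$.

\begin{lemma}\label{lem:or}
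Let $(\tau_i,Z_i)$, $i\in\Z/s\Z$, be switches at distinct primes $q_i$. There is an explicit test with the following properties. Suppose that $f_{q_i}$ is invariant under all values of $\tau_j$ whenever $j\ne i$.

(i) If $f$ passes, then at every point some switch is closed.

(ii) If at every point some switch is closed and all the maps $\phi_{i,z}$ are permutations, then $f$ passes.
\end{lemma}

\begin{proof}
For $k=(k_q)\in\prod\F_q$ write $k_i=k_{q_i}$, and let the test consist of the elements
\[
e_k=\sum_{q\in\SP}k_q\bb_q+\sum_{i:\ k_{i-1}\in Z_{i-1}}\tau_i(k_i).
\]
Fix $z$ and write $\phi_i=\phi_{i,z}$. By the invariance hypothesis,
\[
f_{q_i}(z+e_k)-f_{q_i}(z)=\Psi_i(k):=
\begin{cases}\phi_i(k_i),&k_{i-1}\in Z_{i-1},\\ k_i,&\text{otherwise.}\end{cases}
\]
For any other prime $q$, the value $f_q(z+e_k)$ is $k_q$ plus a function of the $k_i$. So $k\mapsto f(z+e_k)$ is bijective if and only if $\Psi=(\Psi_i)$ is a permutation of $\prod_i\F_{q_i}$.

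If no switch is closed, choose $k_i\in Z_i$ with $k_i'=\phi_i(k_i)\notin Z_i$. Then $k\ne k'$ and $\Psi(k)=k'=\Psi(k')$. This proves (i).

In case (ii), suppose that switch $i$ is closed. Then $\phi_i$ preserves $Z_i$ and its complement, so $\Psi_i(k)$ tells us whether $k_i\in Z_i$. This allows us to recover $k_{i+1}$ from $\Psi_{i+1}(k)$, then $k_{i+2}$, and so on around the cycle. Hence $\Psi$ is injective.
\end{proof}

An \emph{atom} at $q$ with \emph{shift} $h$ is a statement $\partial_hf_q(z)=c$. It corresponds to the switch with $\tau\equiv h-c\bb_q$ and $Z=\{0\}$. For this switch $\phi_z$ is a translation, and the switch is closed exactly when the atom is true. We obtain the following.

\begin{cor}\label{cor:or}
(i) For $h\in G$ and $q\in\SP$, there is a test passed exactly by the labelings for which $f_q$ is $h$-invariant.

(ii) Consider atoms at distinct primes, and labelings for which the function in each atom is invariant under the shifts of the other atoms. There is a test which such a labeling passes if and only if at every point at least one of the atoms is true.
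\end{cor}

\subsection{Witnesses}
Let $\ell,p\in\SP$ with $p\equiv1 \pmod\ell$, and put $C=\langle\ba_\ell,\ba_p\rangle$. The \emph{witness test} for $(\ell,p)$ is the subgroup generated by $C$ and the $\bb_q$ with $q\ne\ell,p$. A labeling passes it if and only if $(f_\ell,f_p)$ is bijective on every coset of $C$.

\begin{lemma}\label{lem:witness}
(i) If $f$ passes the witness test, then every coset of $C$ contains a point with $s_\ell\ne0$.

(ii) Let $\rho:G\to S$ be the quotient by a subgroup that contains $V$ and $G_\ell$ but not $\ba_p$. Let $\SM\subset S$ meet each coset of $\langle\rho(\ba_p)\rangle$ exactly once. Then there are functions $f_\ell,f_p$ which satisfy \eqref{eq:label} and pass the test, such that
\begin{equation}\label{eq:flag}
f_\ell(z)=\bar y_\ell+\one_\SM(\rho z)\,\bar x_\ell+c(\rho z)
\end{equation}
for some $c:S\to\F_\ell$. In particular, $s_\ell(z)=\one_\SM(\rho z)$.
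\end{lemma}

\begin{proof}
(i) If $s_\ell$ vanishes on a coset of $C$, then $f_\ell$ takes each value there a multiple of $\ell$ times. But it must take each value $p$ times.

(ii) On the $p-1$ points outside $\SM$ of each coset of $\langle\rho(\ba_p)\rangle$, let $c$ take every value $(p-1)/\ell$ times. Put $c=0$ on $\SM$. Then \eqref{eq:flag} takes each value $1+\ell\cdot(p-1)/\ell=p$ times on every coset of $C$. Note that $C\cap V=\{0\}$. Inside each coset of $C+V$ choose one coset of $C$. Define $f_p$ there by mapping each level set of $f_\ell$ bijectively to $\F_p$, and extend it by \eqref{eq:label}.
\end{proof}

\section{\textbf{Registers}}\label{sec:registers}

This section contains the main construction. Let $\Phi$ be a Boolean formula in conjunctive normal form with variables $1,\dots,m$ and three literals in each clause, repetitions allowed. We write a literal as a pair $(v,c)$, satisfied when $v$ has the value $c$.

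Take $K=m+2$ and let $\SP$ consist of $25$ primes. The first $17$ primes are called \emph{small}, and are denoted by
\[
\ell_0,\dots,\ell_7\qquad\text{and}\qquad q_i,\ q_i',\ r_i\quad(i=1,2,3).
\]
The other eight are distinct primes $p_0,\dots,p_7>\max(m,59)$ with $p_i\equiv1\pmod{\ell_i}$. By the prime number theorem for arithmetic progressions we can find them of size $O(m)$, so $n=O(m^8)$. Put
\[
W_1=G_{p_0}\oplus G_{p_1},\quad W_2=G_{p_2},\quad W_3=G_{p_3},\quad U=G_{p_4}\oplus\cdots\oplus G_{p_7}.
\]

Suppose that we are also given a set $H_v\subset U$ for each variable $v$, and a set of \emph{demands} $(v,i)$ with $4\le i\le7$. Let $\varepsilon_i\in\{0,1\}$ be the parity of $i$.

\begin{defi}\label{def:model}
A \emph{model} is a map $\beta=(\beta_v):U\to\{0,1\}^m$, invariant under $V\cap U$, such that

(a) $\beta(u)$ satisfies $\Phi$ for every $u\in U$;

(b) $\beta_v$ is invariant under each $h\in H_v$;

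(c) for each demand $(v,i)$, the function $\beta_v$ takes the value $\varepsilon_i$ on every coset of $\langle\ba_{p_i}\rangle$.
\end{defi}

\begin{thm}\label{thm:model}
In time polynomial in the size of these data, one can compute a list of tests which is passed by some labeling if and only if a model exists.
\end{thm}

\subsection{The tests}
We use the eight witness tests for the pairs $(\ell_i,p_i)$. By applying Corollary~\ref{cor:or}(i) to generators, we also impose the following invariances.

\smallskip
(I1) If $q\ne q'$ are small primes, then $f_q$ is $G_{q'}$-invariant.

(I2) The functions $f_{q_i},f_{q_i'},f_{r_i}$ are $W_j$-invariant for $j\ne i$. The functions $f_{q_i},f_{q_i'}$ are also $U$-invariant.
\smallskip

We think of $(f_{q_i},f_{q_i'},f_{r_i})$ as the $i$-th \emph{register}. Its first two functions hold the name of a variable, and the third holds a value. For $1\le v\le m$, put
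\[
\delta_{i,v}=\partial_{(q_i^{v},0)}f_{q_i},\qquad \delta'_{i,v}=\partial_{((q_i')^{m-v},0)}f_{q_i'},
\]
where the shifts lie in $G_{q_i}$ and $G_{q_i'}$ respectively. Consider the following statements about a point $z$:
\[
\begin{array}{llll}
\sN_i(v):&\delta_{i,v}\ne0\text{ and }\delta'_{i,v}\ne0;\qquad&\sB_i(c):&s_{r_i}=c\quad(c=0,1);\\[2pt]
\sN_i^*(v):&\delta_{i,v}=1\text{ and }\delta'_{i,v}=1;&\sM_i:&s_{\ell_i}\ne0 .
\end{array}
\]
Note that $\sN_i^*(v)$ implies $\sN_i(v)$, and that $\sB_i(0)$ and $\sB_i(1)$ exclude each other. We require the following rules at every point.

\smallskip
(R1) $\sM_0\Rightarrow\sN_1^*(1)$.

(R2) $\sM_i\wedge\sN_{i-1}(v)\Rightarrow\sN_i^*(v)$ for $i=2,3$ and all $v$. Also $\sM_1\wedge\sN_3(v)\Rightarrow\sN_1^*(v+1)$ for $v<m$.

(R3) For each clause of $\Phi$, with literals $(v_1,c_1),(v_2,c_2),(v_3,c_3)$,
\[
\sN_1(v_1)\wedge\sN_2(v_2)\wedge\sN_3(v_3)\Rightarrow\sB_1(c_1)\vee\sB_2(c_2)\vee\sB_3(c_3).
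\]

(R4) $\sN_1(v)\wedge\sN_i(v)\Rightarrow\sB_1(c)\vee\sB_i(1-c)$ for $i=2,3$, all $v$, and $c=0,1$.

(R5) $\sN_1(v)\Rightarrow\partial_hf_{r_1}=0$ for all $v$ and all $h\in H_v$.

(R6) $\sM_i\wedge\sN_1(v)\Rightarrow\sB_1(\varepsilon_i)$ for each demand $(v,i)$.
\smallskip

The negation of $\sN_i(v)$ is a disjunction of two atoms, the negation of $\sM_i$ is an atom, and $\sN_i^*(v)$ is a conjunction of two atoms. So each rule is equivalent to one or two disjunctions of atoms at distinct small primes. The shift of an atom at $q$ lies in $G_q$, except for the shift $h\in U$ in (R5). Therefore (I1) and (I2) give the hypothesis of Corollary~\ref{cor:or}(ii), and the rules are expressed by tests. There are polynomially many tests, each with $n$ elements of $O(m\log m)$ bits.

\subsection{From a labeling to a model}
Suppose that $f$ passes all the tests. Let $G'$ be the subgroup of points whose components at the nine primes $q_i,q_i',r_i$ vanish. By (I1) and (I2), on $G'$ the truth of $\sN_i(v)$ depends only on the $W_i$-component. That of $\sB_i(c)$ depends only on the components in $W_i$ and $U$.

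We claim that for all $i$ and $v$ there is a point $w_i(v)\in W_i$ at which $\sN_i(v)$ holds. Lemma~\ref{lem:witness}(i) and (R1) provide $w_1(1)$. Suppose that $w_1(v)$ has been found. The coset $w_1(v)+\langle\ba_{\ell_2},\ba_{p_2}\rangle$ contains a point satisfying $\sM_2$. This point still satisfies $\sN_1(v)$, so by (R2) it satisfies $\sN_2(v)$. Take $w_2(v)$ to be its $W_2$-component. In the same way we obtain $w_3(v)$ and then, if $v<m$, $w_1(v+1)$. The claim follows by induction.

For $u\in U$, put $\beta_v(u)=1$ if $\sB_1(1)$ holds at $w_1(v)+u$, and $\beta_v(u)=0$ otherwise. This function is $(V\cap U)$-invariant by \eqref{eq:label}. We have
\begin{equation}\label{eq:read}
\sB_i(c)\text{ holds at }w_i(v)+u\quad\Longrightarrow\quad\beta_v(u)=c .
\end{equation}
This is clear for $i=1$. For $i=2,3$, apply (R4) at $w_1(v)+w_i(v)+u$. Since $\sB_i(1-c)$ fails there, $\sB_1(c)$ holds.

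Now apply (R3) at $w_1(v_1)+w_2(v_2)+w_3(v_3)+u$. By \eqref{eq:read}, the clause in question is satisfied by $\beta(u)$. This is (a).

The statement $\sN_1(v)$ holds at $w_1(v)+u$ and at $w_1(v)+u+\ba_{r_1}$. By (R5) at these two points, $s_{r_1}$ has the same value at $w_1(v)+u$ and $w_1(v)+u+h$ for each $h\in H_v$. This is (b).

Finally, let $(v,i)$ be a demand. The coset $w_1(v)+u+\langle\ba_{\ell_i},\ba_{p_i}\rangle$ contains a point satisfying $\sM_i$, and $\sN_1(v)$ holds there. By (R6), $\beta_v$ takes the value $\varepsilon_i$ on $u+\langle\ba_{p_i}\rangle$. This is (c), so $\beta$ is a model.

\subsection{From a model to a labeling}
Let $\beta$ be a model, and let $\rho:G\to S$ be the quotient by the subgroup generated by $V$ and the $G_q$ with $q$ small. Denote by $u$ the $U$-component of $z$. Reading digits as integers, define $\nu_i=\nu_i(z)\in\{1,\dots,m\}$ by
\[
\nu_1\equiv\bar x_{p_0}+\bar x_{p_1},\qquad \nu_2\equiv\bar x_{p_2},\qquad \nu_3\equiv\bar x_{p_3}\pmod m .
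\]
Both $\nu_i$ and $\beta(u)$ depend only on $\rho z$. Set
\[
f_{q_i}=\bar y_{q_i}+[x_{q_i}]_{\nu_i},\qquad
f_{q_i'}=\bar y_{q_i'}+[x_{q_i'}]_{m-\nu_i},\qquad
f_{r_i}=\bar y_{r_i}+\beta_{\nu_i}(u)\,\bar x_{r_i}.
\]
These functions satisfy \eqref{eq:label}, (I1) and (I2).

Adding $q^d$ to a number raises its $d$-th digit by $1$ modulo $q$ and leaves the lower digits unchanged. Hence $\delta_{i,v}=\delta'_{i,v}=1$ if $\nu_i=v$. If $\nu_i<v$ then $\delta_{i,v}=0$, and if $\nu_i>v$ then $\delta'_{i,v}=0$. Consequently
\[
\sN_i(v)\iff\sN_i^*(v)\iff\nu_i=v,\qquad\qquad \sB_i(c)\iff\beta_{\nu_i}(u)=c .
\]
Rules (R3), (R4) and (R5) now follow from (a) and (b).

For $0\le i\le7$, form $\SM_i\subset S$ by choosing one point in each coset of $\langle\rho(\ba_{p_i})\rangle$, as follows.
\begin{itemize}
\item For $i=0$, choose a point with $\nu_1=1$.
\item For $i=1$, choose a point with $\nu_1\equiv\nu_3+1\pmod m$.
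\item For $i=2,3$, choose a point with $\nu_i=\nu_{i-1}$.
\item For $i\ge4$, the name $\nu_1$ is constant on the coset. If $(\nu_1,i)$ is a demand, choose a point with $\beta_{\nu_1}(u)=\varepsilon_i$. Otherwise choose any point.
\end{itemize}
The first three choices are possible because $p_i>m$: the name on the left takes every value on the coset, while the right side is constant. The last is possible by (c).

Let $f_{\ell_i},f_{p_i}$ be given by Lemma~\ref{lem:witness}(ii) for $\SM_i$. The witness tests are passed, and $f_{\ell_i}$ satisfies (I1) by \eqref{eq:flag}. The statement $\sM_i$ holds exactly when $\rho z\in\SM_i$, which gives (R1), (R2) and (R6). Thus $f$ passes every test, and Theorem~\ref{thm:model} is proved.\qed

\section{\textbf{A bound for the period}}\label{sec:period}

Here we prove Theorem~\ref{thm:period}. The decomposition by directions, and its reduction modulo $1$, come from \cite{Bha,GT21}. We apply them to a periodic complement, one prime at a time, and use Lemma~\ref{lem:poly} in place of equidistribution. For one-dimensional period bounds of a similar shape, see \cite{LZ}. We first recall the dilation lemma.

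\begin{lemma}[\cite{Tij,Szegedy}]\label{lem:dilation}
If $T\oplus\SJ=\Z^2$ with $\SJ$ periodic, and $r\ge1$ is coprime to $n=\#T$, then $rT\oplus\SJ=\Z^2$.
\end{lemma}

\begin{proof}
We may assume that $r$ is prime. Modulo $r$ we have $\one_{rT}*\one_\SJ\equiv\one_T^{*r}*\one_\SJ=n^{r-1}\equiv1$. So the periodic function $\one_{rT}*\one_\SJ$ is at least $1$. Its mean is $1$, so it is constant.
\end{proof}

For functions on $\Z$, let $\sigma$ be the unit shift and $\Delta=\sigma-1$.

\begin{lemma}\label{lem:poly}
Let $p$ be a prime and $m\ge1$. If $h:\Z\to[0,\frac12]$ has least period $p^t$ and $\Delta^mh$ is integer-valued, then $p^t<p^3m$.
\end{lemma}

\begin{proof}
Suppose that $p^{t-3}\ge m$. The function $\bar h=h \bmod 1$ also has least period $p^t$, and the ring $R=\Z[\Delta]/(\Delta^m)$ acts on it. Let $X=(1+\Delta)^{p^{t-2}}$. For $1\le j<m$, the coefficient $\binom{p^{t-2}}{j}$ is divisible by $p^2$. So $X=1+p^2Y$ with $Y\in R$ nilpotent. By the binomial theorem,
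\[
X^{p^2}-1=p^4Y(1+YY')
\]
for some $Y'\in R$. The left side annihilates $\bar h$ and $1+YY'$ is invertible, so $p^4Y\bar h=0$. Hence $\theta=(X-1)\bar h$ satisfies $p^2\theta=0$ and $(X-1)\theta=0$. It follows that
\[
\bar h(y+jp^{t-2})=\bar h(y)+j\theta(y)\qquad(y,j\in\Z).
\]
Since $p^{t-1}$ is not a period, some $\theta(y)$ has order $p^2$. Then the range of $\bar h$ contains $p^2\ge4$ equally spaced points of the circle, one of which lies in $(\frac12,1)$. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:period}}]
By Proposition~\ref{pro:Bha} there is a least $N$ for which $T$ has an $N$-periodic complement $\SJ$. Counting modulo $N$ gives $n\mid N^2$. Let $N=p^kN'$ with $p$ prime, $k\ge1$ and $p\nmid N'$. If $p\nmid n$, then $\{z:p^kz\in\SJ\}$ is an $N'$-periodic complement by Lemma~\ref{lem:dilation}, contrary to minimality. So $p\mid n$, and it suffices to show that $p^k<4p^4D^7$.

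Translate $T$ so that $0\in T$. Let $w_1,\dots,w_m$ be primitive vectors representing the directions of the nonzero points of $T$. Then $m<n\le D^2$, and each such point is $cw_i$ with $0<|c|<D$. For $i\ne j$, the determinant $d_{ij}=\det(w_i,w_j)$ satisfies $0<|d_{ij}|<2D^2$. Let $p^a,p^e,p^b$ be the largest powers of $p$ strictly below $D$, $2D^2$, $p^3m$ respectively. Put
\[
M_0=p^{a+1}N',\qquad M=p^{e+b}M_0,\qquad M'=p^eM .
\]
Then $M'/N'<4p^4D^7$. We assume that $M'$ is a proper divisor of $N$ and construct an $M'$-periodic complement. This contradiction will finish the proof.

\smallskip
\emph{Step 1. The intersection of $\SJ$ with each coset of $M\Z^2$ is invariant under $Mw_i$ for some $i$.}

The numbers $r=1+jpN'$, $0\le j<p^k$, are coprime to $n$. Average the identities $\sum_{t\in T}\one_\SJ(z-rt)=1$ over these $r$, and group the terms by direction. We obtain
\[
\one_\SJ+\psi_1+\dots+\psi_m=1,
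\]
where the $\psi_i$ are nonnegative and $N$-periodic. The averaged term belonging to $t=cw_i$ is invariant under $pN'cw_i$ and under $Nw_i$. Hence $\psi_i$ is invariant under $M_0w_i$.

Fix $z_0\in\Z^2$. We can write $\psi_i(z_0+M_0z)=g_i(\det(w_i,z))$, where $g_i:\Z\to[0,1]$ has period $p^k$. Then
\begin{equation}\label{eq:ridge}
\sum_{i=1}^mg_i(\det(w_i,z))\in\{0,1\}\qquad(z\in\Z^2).
\end{equation}
Taking differences along all the $w_j$ with $j\ne i$, we find that $\prod_{j\ne i}(\sigma^{d_{ij}}-1)g_i$ is integer-valued. On $p^k$-periodic functions, $\sigma^{p^e}$ is a power of each $\sigma^{d_{ij}}$. So $(\sigma^{p^e}-1)^mg_i$ is integer-valued. Therefore $\Delta^mh_i$ is integer-valued, where $h_i(y)=g_i(p^ey)$.

For $i\ne j$, the pairs $(\det(w_i,z),\det(w_j,z))$ include all of $d_{ij}\Z^2$. Modulo $p^k$ they thus include all of $p^e\Z^2$. By \eqref{eq:ridge}, $\max h_i+\max h_j\le1$. So all the $h_i$, with at most one exception, take values in $[0,\frac12]$. By Lemma~\ref{lem:poly} these have period $p^b$. Hence all the $\psi_i$ but at most one are constant on $z_0+M\Z^2$, and the assertion follows.

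\smallskip
\emph{Step 2. Shortening the period.}

Assign to each coset of $M\Z^2$ an index $i$ as in Step 1. This partitions $\SJ$ into $N$-periodic sets $\SJ_i$, with $\SJ_i$ invariant under $Mw_i$. The sets $E_i=T\oplus\SJ_i$ partition $\Z^2$. So a nontrivial character of $\Z^2/N\Z^2$ occurring in the Fourier expansion of $\one_{E_i}$ also occurs in that of some $\one_{E_j}$, $j\ne i$. It is trivial on $Mw_i$ and $Mw_j$, hence on $Md_{ij}\Z^2+N\Z^2$, which contains $M'\Z^2$. Thus every $E_i$ is $M'$-periodic.

Fix $i$, and choose coordinates $(x,y)$ on $\Z^2$ in which $w_i=(1,0)$. The $y$-coordinates of $T$ lie in an interval of length less than $2D^2$. For $\zeta^M=1$, put
\[
T_\zeta(Y)=\sum_{(x,y)\in T}\zeta^xY^y,\qquad
a_\zeta(y)=\sum_{x\bmod M}\one_{\SJ_i}(x,y)\zeta^x=\sum_{\eta^N=1}c_{\zeta,\eta}\,\eta^{-y}.
\]
The corresponding transform of $\one_{E_i}$ is $\sum_\eta c_{\zeta,\eta}T_\zeta(\eta)\eta^{-y}$. Therefore $c_{\zeta,\eta}T_\zeta(\eta)=0$ whenever $\eta^{M'}\ne1$. Since $pN'\mid M$, such an $\eta$ has degree at least $p^{e+1}\ge2D^2$ over $\Q(e^{2\pi\sqrt{-1}/M})$. So it is not a root of $T_\zeta$ unless $T_\zeta=0$. We conclude that for each $\zeta$, either $T_\zeta=0$ or $a_\zeta$ has period $M'$.

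Let $\SJ_i'$ be the $M'$-periodic set that agrees with $\SJ_i$ on the rows $0\le y<M'$. Passing from $\SJ_i$ to $\SJ_i'$ changes $a_\zeta$ only when $T_\zeta=0$. Hence $\one_T*\one_{\SJ_i'}=\one_{E_i}$. Summing over $i$ shows that the $\SJ_i'$ are disjoint and that their union is an $M'$-periodic complement of $T$.
\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:main}}}\label{sec:proof}

We reduce from \emph{succinct $3$-colouring}. An instance is a Boolean circuit computing the adjacency relation of a graph on the vertex set $\{0,1\}^k$, and the question is whether this graph is $3$-colourable. This problem is $\NEXP$-complete by Papadimitriou and Yannakakis \cite{PY}.

We form two \emph{blocks} of variables. Block $j\in\{1,2\}$ consists of $k$ \emph{address} variables $v_{j,1},\dots,v_{j,k}$ and two \emph{colour} variables. Consider the following condition on the blocks:

\smallskip
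$(*)$ Both colours lie in $\{01,10,11\}$. If the two addresses are equal, so are the colours. If the addresses are adjacent, the colours differ.
\smallskip

It is computed by a circuit of polynomial size. Introducing an auxiliary variable for each gate, we get a formula $\Phi$, as in Section~\ref{sec:registers}, whose satisfying assignments restrict to exactly those assignments of the blocks that satisfy $(*)$.

Let $U_1=G_{p_4}\oplus G_{p_5}$ and $U_2=G_{p_6}\oplus G_{p_7}$. For each of these four primes $p$ and $1\le d\le k$, put
\[
h_{p,d}=\ba_p-(0,p^d)\in G_p .
\]
For every variable $v$ of block $j$, let $H_v$ contain four generators of $U_{3-j}$. For $v=v_{j,d}$, we also put into $H_v$ the elements $h_{p,d}$ for the two primes $p$ of $U_j$, and we make the demands $(v,2j+2)$ and $(v,2j+3)$. For an auxiliary variable, $H_v$ is empty.

\begin{lemma}\label{lem:colour}
A model exists if and only if the graph is $3$-colourable.
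\end{lemma}

\begin{proof}
Let $\beta$ be a model. The values of block $j$ depend only on the $U_j$-component of $u$. We show that every address $\alpha\in\{0,1\}^k$ is taken by block $j$ at some point $u_j(\alpha)\in U_j$.

Suppose that the first $d-1$ address variables have the required values at $u\in U_j$. One of the two demands on $v=v_{j,d}$ asks for the value $\alpha_d$. If $p$ is its prime, then $\beta_v(u+s\ba_p)=\alpha_d$ for some integer $s$. By invariance under $h_{p,d}$, also $\beta_v(u')=\alpha_d$ for $u'=u+s(0,p^d)$. For $d'<d$ we have
\[
(0,p^d)=-p^{d-d'}h_{p,d'},
\]
so the first $d-1$ address variables have the same values at $u'$ as at $u$. Induction on $d$ gives $u_j(\alpha)$.

Let $g_j(\alpha)$ be the colour of block $j$ at $u_j(\alpha)$. Condition $(*)$ holds at $u_1(\alpha)+u_2(\alpha')$ for all $\alpha,\alpha'$. Taking $\alpha=\alpha'$ shows that $g_1=g_2$. Taking $\alpha,\alpha'$ adjacent then shows that $g_1$ is a proper $3$-colouring.

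Conversely, let $g$ be a proper $3$-colouring. Let $\xi_{p,d}\in\{0,\dots,p-1\}$ be the residue of $\bar x_p+[y_p]_d$ modulo $p$. It is invariant under $h_{p,d}$, and also under $\bb_p$ because $d\le K-2$. It takes every value on each coset of $\langle\ba_p\rangle$. Give $v_{j,d}$ the parity of $\xi_{p,d}+\xi_{p',d}$ as its value, where $p,p'$ are the primes of $U_j$. Then both demands on $v_{j,d}$ are met. Give each block the colour that $g$ assigns to its address. Finally, choose the auxiliary variables, as functions of the two addresses, so that $\Phi$ is satisfied. This is a model.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
By Lemma~\ref{lem:colour}, Theorem~\ref{thm:model} and Proposition~\ref{pro:tests}, we can compute in polynomial time a list of points $T$ which is a $\Z^2$-tile if and only if the graph is $3$-colourable. The prime factors of $\#T=nL^2$ are the $25$ primes of $\SP$. This proves hardness.

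For an input of length $s$ we have $\#T\le s$ and, after a translation, $D\le2^{O(s)}$. By Theorem~\ref{thm:period}, a tile has an $N$-periodic complement with $N\le2^{O(s\log s)}$. We can guess $N$ and this complement modulo $N$, and check the tiling, in time polynomial in $N$ and $s$. So the problem is in $\NEXP$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:main}}]
By the nondeterministic time hierarchy theorem \cite{SFM}, some problem in $\NEXP$ cannot be solved in nondeterministic time $O(2^s)$. It reduces to tile recognition with output length $O(s^a)$ for some $a$. So any $0<c<1/a$ has the stated property. In particular, tile recognition is not in $\NP$. If it were in $\coNP$, then $\NEXP\subset\coNP\subset\mathrm{EXP}$. Then $\NEXP=\mathrm{EXP}$ would be closed under complementation, and hence contained in $\NP$, a contradiction.
\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:bitmap}}}\label{sec:bitmap}

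In the bitmap model deep digits are too expensive, so we take $K=1$ and store names in the slopes $s_q$. This requires two more tests. Let $q$ be an odd prime and $\chi$ its quadratic character.

First, for $c\in\F_q$, consider the subgroup generated by $\ba_q-c\bb_q$ and the $\bb_{q'}$ with $q'\ne q$. A labeling passes this test if and only if $f_q$ is injective on the cosets of $\langle\ba_q-c\bb_q\rangle$. Passing implies $s_q\ne c$ everywhere. The test is passed if $f_q$ is affine, with a slope different from $c$, along each coset of $\langle\ba_q\rangle$. We say that it \emph{excludes} the slope $c$.

Second, for $\alpha\in\F_q$ and $\epsilon=\pm1$, choose $\gamma$ with $\chi(\gamma)=\epsilon$ and consider the switch
\[
\tau(k)=\gamma k\,\ba_q-(\gamma\alpha+1)k\,\bb_q,\qquad Z=\{k:\chi(\gamma k)=1\}.
\]
Here $\phi_z(1/\gamma)=s_q(z)-\alpha$. So if the switch is closed at $z$, then
\begin{equation}\label{eq:quad}
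\chi(s_q(z)-\alpha)=\epsilon .
\end{equation}
If $f_q$ is affine along $z+\langle\ba_q\rangle$ with slope $s\ne\alpha$, then $\phi_z(k)=\gamma(s-\alpha)k$. This is a permutation, and the switch is closed exactly when \eqref{eq:quad} holds. We may therefore use statements \eqref{eq:quad} in the disjunctions of Lemma~\ref{lem:or}.

The next fact is standard; compare \cite{GS}.

\begin{lemma}\label{lem:weil}
If $q>4^{t+1}t^2$, then every word in $\{\pm1\}^t$ has the form $(\chi(s-1),\dots,\chi(s-t))$ for some $s\in\F_q$.
\end{lemma}

\begin{proof}
Weil's bound \cite[Theorem 5.41]{LN} gives $|\sum_s\chi(P(s))|\le(\deg P-1)\sqrt q$ for monic squarefree nonconstant $P$. Hence, for any word $(\epsilon_j)$,
\[
\sum_{s\in\F_q}\prod_{j=1}^t\bigl(1+\epsilon_j\chi(s-j)\bigr)\ge q-2^tt\sqrt q>2^tt .
\]
The values $s=1,\dots,t$ contribute at most $2^tt$. Any other $s$ with a nonzero term has the required property.
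\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:bitmap}}]
Membership in $\NP$ is clear for finite groups. For $\Z^2$ and bounded $\omega(\#T)$, it follows from Theorem~\ref{thm:period}. For hardness we reduce from the $3$-colouring of a graph with vertex set $\Z/m\Z$, which is $\NP$-complete \cite{GJ}.

A \emph{label} is a pair $\lambda=(v,c)$ of a vertex and one of three colours. Encode the labels by distinct words in $\{\pm1\}^k$, where $k=\lceil\log_23m\rceil$. A \emph{record} is a word $\lambda_1\lambda_2\epsilon_1\epsilon_2$ of length $t=2k+2$, where $\lambda_i=(v_i,c_i)$ are labels and $\epsilon_i=\pm1$, such that
\[
v_1\text{ adjacent to }v_2\Rightarrow c_1\ne c_2,\qquad
\epsilon_1=1\Rightarrow v_1=v_2+1,\qquad
\epsilon_2=1\Rightarrow\lambda_1=\lambda_2 .
\]
We use seven distinct primes, all of size polynomial in $m$. They are $\ell_1=2$ and $\ell_2=3$, two primes $p_i>m$ with $p_i\equiv1\pmod{\ell_i}$, and three primes $q_1,q_2,q_3>4^{t+1}t^2$. The \emph{word} of $s\in\F_{q_i}$ is $(\chi(s-j))_{j=1}^t$. Impose the following tests.
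\begin{itemize}
\item The witness tests for $(\ell_1,p_1)$ and $(\ell_2,p_2)$.
\item For distinct $q,q'\in\{\ell_1,\ell_2,q_1,q_2,q_3\}$, the function $f_q$ is $G_{q'}$-invariant. Also $f_{q_1}$ is $G_{p_2}$-invariant and $f_{q_2}$ is $G_{p_1}$-invariant.
\item Every slope at $q_3$ whose word is not a record is excluded.
\item For $i=1,2$, $1\le j\le k$ and $\epsilon=\pm1$: either $\chi(s_{q_i}-j)=\epsilon$ or $\chi(s_{q_3}-j-(i-1)k)=-\epsilon$.
\item For $i=1,2$: either $s_{\ell_i}=0$ or $\chi(s_{q_3}-2k-i)=1$.
\end{itemize}

Suppose that $f$ passes. At each point $z_1+z_2$ with $z_i\in G_{p_i}$, the word of $s_{q_3}$ is a record. Its label $\lambda_i$ consists of the first $k$ letters of the word of $s_{q_i}$, so it depends only on $z_i$. Let $\Lambda_i$ be the set of labels $\lambda_i$ that occur. By Lemma~\ref{lem:witness}(i) and the last family of tests, for every $z_2$ there is $z_1$ with $\epsilon_1=1$, and for every $z_1$ there is $z_2$ with $\epsilon_2=1$. Thus if the vertex $v$ occurs in $\Lambda_2$, then $v+1$ occurs in $\Lambda_1$; moreover $\Lambda_1\subset\Lambda_2$. It follows that every vertex occurs in $\Lambda_1$. Choose one label in $\Lambda_1$ for each vertex. Any two of these appear together in a record, so they form a proper colouring.

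Conversely, let $g$ be a proper colouring, and let $S=\F_{p_1}\times\F_{p_2}$ be the quotient of $G$ with coordinates $(x_{p_1},x_{p_2})$. Put $v_i=x_{p_i}\bmod m$ and $\lambda_i=(v_i,g(v_i))$. Form $\SM_1$ by choosing a point with $v_1=v_2+1$ on each line in the first direction. Form $\SM_2$ by choosing a point with $v_2=v_1$ on each line in the second direction. Put $\epsilon_i=1$ on $\SM_i$ and $\epsilon_i=-1$ elsewhere. Every point of $S$ now carries a record.

By Lemma~\ref{lem:weil} we can choose a slope $s_3$, as a function on $S$, whose word is this record. For $i=1,2$ we can also choose a slope $s_i$, depending only on $\lambda_i$, whose word has no zero letter and begins with $\lambda_i$. Put $f_{q_i}=y_{q_i}+s_ix_{q_i}$ for $i=1,2,3$, and take $f_{\ell_i},f_{p_i}$ from Lemma~\ref{lem:witness}(ii). This labeling passes all the tests.

Since $N=n$ and the number of tests are polynomial in $m$, Proposition~\ref{pro:tests} yields a set $T$ of polynomial diameter, with $\omega(\#T)=7$, which is a $\Z^2$-tile if and only if the graph is $3$-colourable. If $T$ is a tile, it has an $LN$-periodic complement. So the same condition is equivalent to $T$ mapping injectively onto a tile of $(\Z/LN\Z)^2$. Injectivity can be checked directly, and the statement about finite groups follows.
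\end{proof}

\end{document}
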